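# Branched rulings and Legendrian contact homology in $\mathbb R^3$: vanishing, torsion and the word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the homology of the fully noncommutative Chekanov–Eliashberg DGA, over $\mathbb Z$, of an arbitrary Legendrian link in $\mathbb R^3$. It is nonzero exactly when the front has a *branched ruling*, a condition that can be checked in polynomial time. It is always a free abelian group. It embeds in an explicit free product of Leavitt rings and a free ring, so one can decide whether a given cycle is a boundary. We also decide whether finite-dimensional representations exist, and show that every positive integer occurs as the minimal dimension of a representation for some knot.

## 1. Introduction

The Chekanov–Eliashberg DGA $(A,\partial)$ of a Legendrian [Ch] is defined over $\mathbb Z$ [ENS, EES]. Its differential can be computed with signs: from a diagram for links in $\mathbb R^3$, and from Morse flow trees in higher dimensions by Karlsson's orientation scheme [K]. But $A$ is a noncommutative algebra of infinite rank, and knowing $\partial$ does not tell us the homology $H(A)$. Is $H(A)$ zero? Does it have torsion? Is a given cycle a boundary? We answer these questions for all Legendrian links in $\mathbb R^3$.

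Throughout, $A$ is the fully noncommutative DGA of [EN], in which the base point variables $t_i^{\pm1}$ do not commute with Reeb chords. Ng's *characteristic algebra* [Ng] is the quotient $\bar A$ of $A$ by the two-sided ideal generated by $\partial A$. A *representation* is an ungraded $\bar A$-module.

### Previous results

- A one-dimensional representation exists if and only if the front has a normal ruling [F, FI, Sa, Lev].
- A $d$-dimensional representation over $\mathbb Z/2$ exists if and only if a certain $d$-strand satellite has a normal ruling [NR]. Such representations are counted in [LR, MuR].
- $H(A)$ can be nonzero when there is no finite-dimensional representation. Such examples were treated individually [SV, Si2].
- Over a field, $H(A)$ injects into $\bar A$ for semifree DGAs with an action filtration [DR].
- *Linearized* contact homology of knots can have arbitrary torsion [LN, BC].
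- For rainbow closures of positive braids, $H(A)$ was recently computed by Casals and Simons [CS].

There are also negative results. For general finitely generated semifree DGAs, acyclicity is undecidable [MR]. In high dimensions there are Legendrian spheres whose contact homology vanishes in some characteristics but not in others [LS]. To my knowledge, no vanishing criterion, decision procedure or torsion theorem was known for the full homology of a general link in $\mathbb R^3$.

### Results

Every Legendrian link has a plat front, obtained from any front by pulling the cusps to the two sides. This adds only polynomially many crossings. A plat on $N$ strands, with $N$ even, is given by a word $\sigma_{k_1}\cdots\sigma_{k_m}$. Positions are numbered $1,\dots,N$ from the top, and $\sigma_k$ crosses positions $k$ and $k+1$. *Slice $j$*, for $0\le j\le m$, is a vertical line between the left and right cusps with $j$ crossings to its left.

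A *bar* is a pair $\{p,q\}$ of distinct positions. The *cusp bars* are the pairs $\{2i-1,2i\}$. A *tile* at $\sigma_k$ is one of the following.

- A *pass*. It has one left bar $b\ne\{k,k+1\}$ and one right bar, obtained from $b$ by exchanging $k$ and $k+1$.
- A *switch*. It consists of two bars $\{k,s\}$ and $\{k+1,r\}$ with four distinct endpoints, which are nested or disjoint as intervals. Both are left bars and both are right bars.

**Definition.** Let $B_0,\dots,B_m$ be sets of bars. A tile at the $j$th crossing is *admissible* if its left bars lie in $B_{j-1}$ and its right bars lie in $B_j$. The sequence $(B_j)$ is a **branched ruling** if:

1. $B_0$ and $B_m$ both equal the set of cusp bars;
2. for each $j\geq1$, every bar of $B_{j-1}$ is a left bar, and every bar of $B_j$ is a right bar, of some admissible tile at the $j$th crossing.

If each $B_j$ is a perfect matching, this is an ungraded normal ruling [F, PC]. In general several bars may end on the same strand.

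**Theorem A.** *For a Legendrian link with a plat front, the following are equivalent.*

1. *$H(A)\neq0$.*
2. *$H(A\otimes R)\ne0$ for some nonzero commutative ring $R$.*
3. *$H(A\otimes R)\ne0$ for every nonzero commutative ring $R$.*
4. *The front has a branched ruling.*

*These conditions are decidable in polynomial time.*

**Theorem B.** *For every Legendrian link in $\mathbb R^3$, the group $H(A)$ is free abelian. Hence $H(A\otimes R)=H(A)\otimes R$ for every commutative ring $R$.*

So, in contrast with the linearized theory, the mod 2 homology determines the integral homology additively.

For $r,\ell\ge1$, the Leavitt ring $L(r,\ell)$ [Lea] is generated by the entries of an $r\times\ell$ matrix $X$ and an $\ell\times r$ matrix $Y$, subject to $XY=1$ and $YX=1$.

**Theorem C.** *Suppose the front has a branched ruling. From the front one can compute a ring $\mathcal L$ and a ring homomorphism $\varphi:A\to\mathcal L$ with $\varphi\partial=0$, such that:*

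1. *$\mathcal L$ is the free product of finitely many Leavitt rings and a finitely generated free ring;*
2. *the induced ring maps $H(A)\to\bar A\to\mathcal L$ are split injective as maps of abelian groups.*

*Consequently there is an algorithm which, given any plat front and a cycle in its DGA over $\mathbb Z$, $\mathbb Q$ or $\mathbb Z/p$, decides whether the cycle is a boundary. The word problem in the characteristic algebra is solvable as well.*

A *ruling of weight $d$* assigns a nonnegative integer to each tile at each crossing. Each crossing then gives weights to the bars in its two adjacent slices, by summing over tiles. We require the two weightings of each interior slice to agree. In slices $0$ and $m$, we require weight $d$ on the cusp bars and $0$ on all others.

**Theorem D.** *Let $\Bbbk$ be any field.*

1. *There is a $d$-dimensional representation over $\Bbbk$ if and only if there is a ruling of weight $d$.*
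2. *The existence of a nonzero finite-dimensional representation is decidable in polynomial time.*
3. *For every $n\ge1$ there is a Legendrian knot which has a $d$-dimensional representation over $\Bbbk$ if and only if $n$ divides $d$.*

Following Sivek [Si2], Ng and Rutherford [NR, §1] asked whether a knot can have a representation of dimension 3 but none of dimension 1 or 2. Part 3 answers yes.

**Scope.** If the $t_i$ are made central or set to $\pm1$, the absence of a branched ruling still forces the homology to vanish. I do not prove the converse, or Theorems B and C, for these quotients. I also do not address the isomorphism problem for two DGAs.

**Sources of the method.** Describing a front by filtered complexes on its slices goes back to [Ba, PC]; see also [Si1, STZ, NRSSZ]. The groups $S_b$ below come from the method of functorial filtrations, as in [CB]. Lemma 7 combines Schanuel's argument with the Eilenberg swindle. The main new steps are Lemma 4, which analyses a crossing for arbitrary abelian groups, and Theorem 8, which covers DG modules by modules with free homology.

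## 2. The DGA as a sequence of filtrations

Orient the link. In each slice, put $\epsilon_p=1$ if strand $p$ points right and $\epsilon_p=-1$ otherwise. Place a base point at every right cusp. Then
$$A=\mathbb Z\langle a_1,\dots,a_m,\ c_i,\ t_i^{\pm1}\ (1\le i\le N/2)\rangle .$$
We need only the grading mod 2. The $t_i$ are even, the $c_i$ are odd, and a crossing $a$ at position $k$ satisfies $(-1)^{|a|}=\epsilon_k\epsilon_{k+1}$.

Let $W_j(p,q)$, for $p<q$, count partial disks which start at a left cusp and meet slice $j$ in the interval from $p$ to $q$. Thus $W_0(2i-1,2i)=1$, and the other entries of $W_0$ vanish. Write $k=k_j$, $a=a_j$, $W=W_{j-1}$ and $W'=W_j$. For $p<k$ and $q>k+1$,
$$
\begin{aligned}
W'(p,k)&=W(p,k+1)+W(p,k)a, & W'(p,k+1)&=W(p,k),\\
W'(k+1,q)&=W(k,q)-(-1)^{|a|}aW(k+1,q), & W'(k,q)&=W(k+1,q).
\end{aligned}\tag{1}
$$
Also $W'(k,k+1)=0$, and the remaining entries are unchanged. The standard differential [Ng, EN], with the signs recalled in [LN, §2.1], is
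$$\partial a_j=W_{j-1}(k_j,k_j+1),\qquad \partial c_i=t_i+W_m(2i-1,2i),\qquad \partial t_i=0.$$

The usual DGA has one base point per component. Sliding a base point through a crossing changes the DGA by an isomorphism. When all base points of a component are adjacent, they enter $\partial$ only through their product [NR, §2]. Hence the usual DGA is a retract of $A$, and all four theorems pass from $A$ to it.

Let $A_j$ be the sub-DGA generated by $a_1,\dots,a_j$. A *module* over $A$ or $A_j$ is an ordinary left module $M$ with an additive map $\delta$ such that
$$\delta^2=0,\qquad \delta(xv)=(\partial x)v+(-1)^{|x|}x\,\delta v .$$
We do not require $M$ to be graded. Representations are the $A$-modules with $\delta=0$.

For an $A_j$-module $M$, let $C_j(M)=M^N$, with the upper triangular operator
$$D_j=\operatorname{diag}(\epsilon_1,\dots,\epsilon_N)\,(\delta-W_j).$$
Let $F_p$ be the sum of the first $p$ coordinates. Let $P_j$ be the identity matrix, except for the block $\begin{pmatrix}a_j&1\\1&0\end{pmatrix}$ in positions $k,k+1$, where $k=k_j$.

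**Lemma 1.**

(a) *Each $C_j(M)$ is an acyclic complex. The map $P_j:C_j(M)\to C_{j-1}(M)$ is a chain isomorphism and takes $F_p$ onto $F_p$ for $p\ne k$.*

(b) *Let $M$ be an $A_{j-1}$-module. Its extensions to $A_j$ correspond bijectively, by $Q=P_j(F_k)$, to the subcomplexes $Q\subset C_{j-1}(M)$ with $F_k\cap Q=F_{k-1}$ and $F_k+Q=F_{k+1}$.*

*Proof.* (a) The identity $D_{j-1}P_j=P_jD_j$ is (1) outside the $2\times 2$ block. Inside the block it is the module identity for $a_j$. The complex $C_0(M)$ is a sum of cones of identity maps, so it is acyclic.

(b) Subgroups $Q$ satisfying the two equations are graphs. Modulo $F_{k-1}$, such a subgroup consists of the vectors $(\alpha v,v)$ in coordinates $k,k+1$, for a unique additive map $\alpha$. It is invariant under $D_{j-1}$ exactly when $\epsilon_k(\delta\alpha-\partial a_j)=\epsilon_{k+1}\alpha\delta$. This is the module identity for $a_j=\alpha$. ∎

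## 3. Bars

A *complex* is an abelian group $C$ with an endomorphism $D$ such that $D^2=0$. A *filtered complex* has subcomplexes $0=F_0\subset\dots\subset F_N=C$. We now also allow *degenerate* bars $\{p,p\}$, and passes of them. These never occur in a ruling.

Put $Z_{p,q}=F_q\cap D^{-1}F_p$. For a bar $b=\{p,q\}$ with $p\le q$, define
$$S_b(C)=Z_{p,q}/(Z_{p-1,q}+Z_{p,q-1}).$$

Let $I_b$ be the filtered complex with basis $x,Dx$, where $x$ has level $q$ and $Dx$ has level $p$. Morphisms $I_b\to C$ correspond to elements of $Z_{p,q}$. We have $S_b(I_b)=\mathbb Z$ and $S_{b'}(I_b)=0$ for $b'\ne b$.

**Lemma 2.** *Let $\pi:C'\to C$ be a morphism of filtered complexes, with $C$ acyclic. If $\pi$ is onto on every $S_b$, then it is onto on every $Z_{p,q}$. In particular it is onto on each $F_p$, and every morphism $I_b\to C$ lifts to $C'$.*

*Proof.* Let $Y_{p,q}=\pi Z_{p,q}(C')$. We first show that $Z_{p,q}=Y_{p,q}+Z_{0,q}$, by induction on $p+q$. This is trivial for $p=0$. For $p>q$ we have $Z_{p,q}=Z_{p-1,q}$. For $1\le p\le q$, the hypothesis gives $Z_{p,q}=Y_{p,q}+Z_{p-1,q}+Z_{p,q-1}$. This proves the claim.

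Acyclicity now gives $Z_{0,q}=DZ_{q,N}=DY_{q,N}\subset Y_{0,q}$. ∎

**Lemma 3.** *The group $S_{\{p,p\}}$ is the quotient of $F_p/F_{p-1}$ by its cycles. If $F_e$ is acyclic for every even $e$, then $S_{\{2i-1,2i\}}=H(F_{2i}/F_{2i-1})$ naturally, and $S_b=0$ for every other nondegenerate bar.*

*Proof.* The first statement is the definition.

The surjection $Z_{2i-1,2i}\to H(F_{2i}/F_{2i-1})$ has kernel $F_{2i-1}+DF_{2i}$. This is the denominator of $S_{\{2i-1,2i\}}$, because acyclicity of $F_{2i}/F_{2i-2}$ gives $Z_{2i-2,2i}=F_{2i-2}+DF_{2i}$.

For any other $p<q$ there is an even $e$ with $p\le e<q$. Given $x\in Z_{p,q}$, choose $x'\in F_e$ with $Dx'=Dx$. Then $x'\in Z_{p,q-1}$ and $x-x'\in Z_{p-1,q}$. ∎

## 4. The crossing lemma

A *crossing complex at $k$* is a complex with two filtrations $F,F'$ such that
$$F_p=F'_p\ \ (p\ne k),\qquad F_k\cap F'_k=F_{k-1},\qquad F_k+F'_k=F_{k+1}.$$
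Morphisms preserve both filtrations. We write $S_b$ and $S'_b$ for the groups defined by $F$ and $F'$. For an $A_j$-module $M$, Lemma 1 makes $C_{j-1}(M)$ a crossing complex with $F'=P_jF$, and $S'_b=S_b(C_j(M))$.

Order the positions other than $k$ by
$$k+1\prec k+2\prec\dots\prec N\prec1\prec\dots\prec k-1 .$$
For $r,s\notin\{k,k+1\}$, the bars $\{k,s\}$ and $\{k+1,r\}$ form a switch exactly when $r\prec s$.

Each tile has a *model*, which is a crossing complex.

- For a pass with left bar $b$, take $I_b$. Define $F'$ by exchanging the levels $k$ and $k+1$.
- For a switch, take $I_{\{k,s\}}\oplus I_{\{k+1,r\}}$. Let $x,w$ be the basis elements of levels $k,k+1$. Put $y=w-x$ and $F'_k=F_{k-1}+\mathbb Zy$.

With respect to $F$, a model is the sum of the $I_b$ over its left bars. With respect to $F'$, it is isomorphic to the sum over its right bars. To see this for a switch, we find a partner of level $s$ for $y$. If $s>k+1$, then $k+1<r<s$, so $y$ has a primitive of level $s$. If $s<k$, then $Dy$ has level $s$, because $Dw$ is zero or has level $r<s$. In both cases we can replace $x$ and its partner in the basis by $y$ and its partner.

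Since $x=w-y$, this also shows that exchanging $F$ and $F'$ turns models into models.

**Lemma 4.** *Let $C$ be an acyclic crossing complex, and let $0\ne\xi\in S_b(C)$. There is a tile with $b$ as a left bar, and a morphism from its model to $C$, with these properties:*

- *the generator of $S_b$ maps to $\xi$;*
- *the generators belonging to all left and right bars of the tile have nonzero images.*

*The same holds with left and right exchanged.*

*Proof.* By symmetry it is enough to prove the first statement. Put
$$L=F_{k-1},\quad X=F_k,\quad Y=F'_k,\quad G=F_{k+1},$$
so that $X\cap Y=L$ and $X+Y=G$.

*Easy cases.* If $b$ avoids $k$ and $k+1$, then $S_b=S'_b$, and we use a pass.

If $b=\{k,k\}$, then $\xi$ is represented by $x\in X$ with $Dx\notin L$. Then $Dx\notin Y$, so the pass given by $x$ works. If $b=\{k+1,k+1\}$, represent $\xi$ by $y\in Y$. Then $Dy\notin X$, so $Dy\notin L$, and the pass given by $y$ works.

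The case $b=\{k,k+1\}$ does not occur. Indeed, if $x\in X$, $y\in Y$ and $D(x+y)\in X$, then $Dy\in L$. So $x+y\in Z_{k,k}+Z_{k-1,k+1}$.

*Notation for the remaining cases.* Put $E_r=DF_r$ for $r\ge k+1$, and $E_r=D^{-1}F_r$ for $r<k$. These groups increase along $\prec$, and $E_N=D^{-1}F_0$ by acyclicity. The smallest is $DX+DY$ and the largest is $D^{-1}L$.

For $r\ne k+1$, let $r^-$ be the predecessor of $r$. Then
$$
S_{\{k,r\}}=\frac{X\cap E_r}{L\cap E_r+X\cap E_{r^-}},\qquad
S_{\{k+1,r\}}=\frac{G\cap E_r}{X\cap E_r+G\cap E_{r^-}}.\tag{2}
$$
For $r<k$ this is the definition. For $r>k+1$ the identification is induced by $D$. The groups $S'$ are given by (2) with $Y$ in place of $X$.

An element of $X\cap E_r$ or of $Y\cap E_r$ gives a morphism from a pass. For $k+1\prec r\prec s$, elements
$$x\in X\cap E_s,\qquad y\in Y\cap E_s,\qquad w=x+y\in E_r\tag{3}$$
give a morphism from a switch. (For a partner level above $k+1$, choose a primitive at that level.) The four classes belonging to the switch are
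$$[x]\in S_{\{k,s\}},\quad [y]'\in S'_{\{k,s\}},\quad [w]\in S_{\{k+1,r\}},\quad [w]'\in S'_{\{k+1,r\}}.$$

Suppose that (3) holds with $r\prec s$, and that $[x]=0$. Write $x=l+x_1$ with $l\in L\cap E_s$ and $x_1\in X\cap E_{s^-}$. Then $y+l=w-x_1\in Y\cap E_{s^-}$. Together with the symmetric argument, this gives:
$$[x]=0\iff[y]'=0,\ \text{ and in that case }\ w\in X\cap E_{s^-}+Y\cap E_{s^-}.\tag{4}$$

*Case $b=\{k,s\}$.* Represent $\xi$ by $x\in X\cap E_s$. If $x$ has nonzero class in $S'_{\{k+1,s\}}$, use a pass. Otherwise (3) has a solution with $[x]=\xi$ and $r=s^-$. Among all solutions with $[x]=\xi$, choose one with $r$ minimal, allowing $r=k+1$.

If $r=k+1$, then $w=Dx_1+Dy_1$ with $x_1\in X$ and $y_1\in Y$. So $x-Dx_1\in X\cap Y=L$, which gives $\xi=0$. Hence $r\ne k+1$.

If $[w]=0$, we can subtract an element of $X\cap E_r$ from both $x$ and $w$ so that $w\in E_{r^-}$. This leaves $[x]$ unchanged and contradicts minimality. If $[w]'=0$, we change $y$ in the same way. So both classes are nonzero. Finally $[y]'\ne0$ by (4), and the switch works.

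*Case $b=\{k+1,r\}$.* Any representative $w$ of $\xi$ can be written as $x+y$ with $x\in X$ and $y\in Y$. Since $Dw\in L$, both $Dx$ and $Dy$ lie in $X\cap Y=L$. So (3) has a solution with $[w]=\xi$ for some $s\succeq r$. Choose one with $s$ minimal.

If $s=r$, then $y\in Y\cap E_r$ represents $\xi$. Its class in $S'_{\{k,r\}}$ is nonzero, because the denominator of that group is contained in the denominator of $S_{\{k+1,r\}}$. Use a pass.

If $s\succ r$, then $[x]$ and $[y]'$ are nonzero by (4) and minimality. If $[w]'$ were zero, $\xi$ would have a representative in $Y\cap E_r$, and we could take $s=r$. So the switch works. ∎

## 5. Proof of Theorem A

**Proposition 5.** *Let $M$ be an $A$-module with $H(M)\ne0$. Let $B_j(M)$ be the set of nondegenerate bars $b$ with $S_b(C_j(M))\ne0$. Then $(B_j(M))$ is a branched ruling.*

*Proof.* The condition at crossings is Lemma 4. At slice $0$, Lemma 3 applies. At slice $m$, the element $W_m(2i-1,2i)=\partial c_i-t_i$ acts invertibly on $H(M)$. Its cone $F_{2i}/F_{2i-2}$ is therefore acyclic, and Lemma 3 applies again. ∎

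**Construction 6.** Let $V$ be an abelian group with $\delta=0$. Put $U_0=C_0(V)$, with $F'=F$. Suppose we are given:

- a crossing complex $U_j$ at $k_j$ for each $1\le j\le m$, such that $(U_m,F')$ has acyclic $F'_e$ for all even $e$;
- isomorphisms of filtered complexes $g_j:(U_{j-1},F')\to(U_j,F)$;
- arbitrary endomorphisms $c_i$ of $V$.

These data define a representation on $V$, as follows. We construct the action of $a_j$ and filtered isomorphisms $\psi_j:C_j(V)\to(U_j,F')$ inductively, starting from $\psi_0=\mathrm{id}$. Define $a_j$ by Lemma 1(b), using $Q=(g_j\psi_{j-1})^{-1}F'_{k_j}$. Then put $\psi_j=g_j\psi_{j-1}P_j$.

At the end, each $F_{2i}/F_{2i-2}$ of $C_m(V)$ is acyclic. Since $\delta=0$, this means that $W_m(2i-1,2i)$ acts bijectively. Put $t_i=-W_m(2i-1,2i)$.

A union of branched rulings is a branched ruling. So if one exists, there is a maximal one. From now on $(B_j)$ denotes the maximal one. Let $T_j$ be the direct sum of the models of its admissible tiles at the $j$th crossing, and let $T_0=C_0(\mathbb Z)$. By the definition of a branched ruling,
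$$(T_{j-1},F')\cong\bigoplus_{b\in B_{j-1}}I_b^{\,\ell(j,b)},\qquad (T_j,F)\cong\bigoplus_{b\in B_{j-1}}I_b^{\,r(j,b)},\tag{5}$$
with all exponents at least $1$. Also $(T_m,F')$ is a sum of cusp bars.

*Proof of Theorem A.* The implications $3\Rightarrow2\Rightarrow1$ are clear. Proposition 5 with $M=A$ gives $1\Rightarrow4$.

For $4\Rightarrow3$, let $V$ be a free $R$-module of countably infinite rank, and put $U_j=T_j\otimes V$. Since $V^\ell\cong V^r$, formula (5) provides $R$-linear isomorphisms $g_j$. Construction 6, with $c_i=0$, gives a nonzero $R$-linear representation. So $1$ is not a boundary in $A\otimes R$.

To decide condition 4, start with the cusp bars in slices $0$ and $m$, and all nondegenerate bars in the other slices. Repeatedly delete any bar that belongs to no admissible tile at one of its adjacent crossings. A bar of a branched ruling is never deleted. So a branched ruling exists if and only if the process stops without deleting a bar from slice $0$ or $m$. There are $O(mN^2)$ bars and tiles, so the running time is polynomial. ∎

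**Example.** Sivek [Si2] proved nonvanishing for the $m(10_{132})$ knot with word
$$4,5,3,5,3,2,4,1,3,2,4,2,5,1,3,2,4,4,3,5,4,2$$
by constructing an infinite-dimensional representation. Here is a branched ruling of this front, with $pq$ standing for $\{p,q\}$. Start with $12,34,56$. Let all bars pass, except at five crossings, after which the sets of bars are as follows.

| Crossing | Bars after the crossing |
|---|---|
| 3 | 12, 36, 45 |
| 4 | 12, 36, 45, 46 |
| 13 | 13, 15, 16, 25, 45 |
| 16 | 15, 26, 34, 35 |
| 17 | 15, 26, 34 |

## 6. Proof of Theorem B

Work in one of three categories: complexes, filtered complexes, or crossing complexes at $k$. Let $\mathcal S$ be a finite set of finitely generated objects. Let $U_{\mathcal S}$ be the direct sum of countably infinitely many copies of each. A morphism $\pi:U\to C$ is an *$\mathcal S$-cover* if:

1. $U\cong U_{\mathcal S}$;
2. every morphism from a member of $\mathcal S$ to $C$ lifts to $U$;
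3. $\pi$ vanishes on a direct summand isomorphic to $U_{\mathcal S}$.

**Lemma 7.** *Every countable object $C$ has an $\mathcal S$-cover. Any two $\mathcal S$-covers of $C$ are isomorphic over $C$.*

*Proof.* For existence, take countably infinitely many copies of $T$ for each $T\in\mathcal S$ and each morphism $T\to C$, including the zero morphism.

Let $(U,\pi)$ and $(U',\pi')$ be covers. Conditions 1 and 3, together with $U_{\mathcal S}\oplus U_{\mathcal S}\cong U_{\mathcal S}$, give
$$(U,\pi)\cong(U\oplus U',(\pi,0)),\qquad (U',\pi')\cong(U\oplus U',(0,\pi')).$$
Conditions 1 and 2 give morphisms $u,v$ with $\pi u=\pi'$ and $\pi'v=\pi$. Then
$$(\pi,0)\begin{pmatrix}1&u\\0&1\end{pmatrix}=(\pi,\pi')=(0,\pi')\begin{pmatrix}1&0\\v&1\end{pmatrix},$$
and both matrices are automorphisms. ∎

Regard $\mathbb Z$ as a complex with zero differential. Let $I$ be the complex with basis $x,\delta x$.

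**Theorem 8.** *Let $M$ be a countable $A$-module with $H(M)\ne0$. There is an $A$-module $V$, which as a complex is a direct sum of copies of $\mathbb Z$ and $I$, and a module map $\pi:V\to M$ which is onto on cycles.*

*If $M$ is a representation, then $V$ can be chosen to come from Construction 6 with $U_j=T_j\otimes V$.*

*Proof.* If $\delta=0$ on $M$, put $B_j^+=B_j$. Otherwise let $B_j^+$ be $B_j$ together with all degenerate bars. By Lemma 3 and Proposition 5, $S_b(C_j(M))=0$ unless $b\in B_j^+$. A *$B_j^+$-cover* means a cover for the set $\{I_b:b\in B_j^+\}$.

**Step 1: the left cusps.** Let $V_0\to M$ be a $\{\mathbb Z\}$-cover. Let $V_1\to M$ be an $\{I\}$-cover if $\delta\neq0$, and put $V_1=0$ otherwise. Let $\pi:V=V_0\oplus V_1\to M$ be the sum. It is onto, and it is onto on cycles.

The filtered complex $C_0(\mathbb Z)$ is the sum of the $I_b$ over all cusp bars. Likewise $C_0(I)$ is the sum over all degenerate bars, with generators the copies of $x$ in the $N$ coordinates. So $\pi^N:C_0(V)\to C_0(M)$ satisfies conditions 1 and 3 for a $B_0^+$-cover. It is onto on every $S_b$ by Lemma 3, so condition 2 follows from Lemma 2.

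**Step 2: the crossings.** Suppose that $V$ has been made an $A_{j-1}$-module, that $\pi$ is a module map, and that $\pi^N:C_{j-1}(V)\to C_{j-1}(M)$ is a $B_{j-1}^+$-cover. We prove the same for $j$.

View $C=C_{j-1}(M)$ as a crossing complex. Let $U_j\to C$ be a cover by the models of the tiles admissible for $B_{j-1}^+$ and $B_j^+$. Every tile supplied by Lemma 4 is admissible, since its bars carry nonzero classes. So $U_j\to C$ is onto on all $S_b$ and all $S'_b$.

Each bar of $B^+_{j-1}$ is a left bar of an admissible tile, and each bar of $B_j^+$ is a right bar of one. Together with Lemma 2, this shows that $U_j\to C$ is a $B_{j-1}^+$-cover for $F$ and a $B_j^+$-cover for $F'$.

Lemma 7 now gives a filtered isomorphism $h_j:C_{j-1}(V)\to(U_j,F)$ over $C$. Define the action of $a_j$ on $V$ by Lemma 1(b), using $Q=h_j^{-1}F'_{k_j}$.

The map $\pi^N$ sends $Q$ into $F'_{k_j}C$. Since both subgroups are graphs of $a_j$, this says that $\pi a_j=a_j\pi$. Finally, $h_jP_j$ identifies $C_j(V)\to C_j(M)$ with the $B_j^+$-cover $(U_j,F')\to(C,F')$.

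**Step 3: the right cusps.** Fix $i$ and write $t=t_i$, $c=c_i$ and $\omega=W_m(2i-1,2i)$. The complex $C_m(V)$ is a sum of cusp bars and degenerate bars. So its quotient $F_{2i}/F_{2i-2}$ is acyclic, and $-\omega$ induces an automorphism $\tau$ of $H(V)=V_0$.

We first define $t$ on $V$. On $H(M)$ we have $t=-\omega$. So for each basis element $v$ of $V_0$, the element $t\pi v-\pi\tau v$ is a boundary. Write it as $\pi\delta v_1$ with $v_1\in V_1$, and put $tv=\tau v+\delta v_1$.

If $V_1\ne0$, then $\pi|_{V_1}$ and $t\pi|_{V_1}$ are both $\{I\}$-covers of $M$. Lemma 7 gives a chain automorphism $t$ of $V_1$ with $\pi t=t\pi$. Altogether $t$ is a chain map of $V$ commuting with $\pi$. It is triangular with invertible diagonal blocks, so it is invertible.

Next we define $c$. The chain map $t+\omega$ induces zero on $H(V)$. Since $V$ is a sum of copies of $\mathbb Z$ and $I$, we can write $t+\omega=\delta\gamma+\gamma\delta$. The map $e=c\pi-\pi\gamma:V\to M$ then anticommutes with $\delta$.

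Because $\pi$ is onto and is onto on cycles, $e$ lifts on each summand of $V$ to a map $\tilde e:V\to V$ that anticommutes with $\delta$. Put $c=\gamma+\tilde e$. Then $\delta c+c\delta=t+\omega$ and $\pi c=c\pi$. This makes $V$ an $A$-module and $\pi$ a module map.

If $\delta=0$, then $V$ is free of countably infinite rank, so $U_j\cong T_j\otimes V$. Put $\psi_0=\mathrm{id}$, $\psi_j=h_jP_j$ and $g_j=h_j\psi_{j-1}^{-1}$. With these data, Construction 6 reproduces $V$. ∎

*Proof of Theorem B.* We may assume $H(A)\ne0$. Apply Theorem 8 to $M=A$, and choose a cycle $v\in V$ with $\pi v=1$. Then $x\mapsto xv$ is a chain map $A\to V$ and a section of $\pi$. So $H(A)$ is a direct summand of the free abelian group $H(V)=V_0$. The second statement follows from the universal coefficient theorem. ∎

## 7. Proof of Theorem C

**The ring $\mathcal L$.** Let $V$ be an abelian group. Let $b=\{p<q\}$ and $b'=\{p'<q'\}$ be bars, with generators $x$ and $x'$. A morphism $I_b\otimes V\to I_{b'}\otimes V$ has the form
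$$x\otimes v\mapsto x'\otimes\alpha v+Dx'\otimes\beta v .$$
Here $\alpha,\beta\in\operatorname{End}V$ are arbitrary, except that $\alpha=0$ unless $p'\le p$ and $q'\le q$, and $\beta=0$ unless $p'\le q$.

By (5), a morphism $g_j:(T_{j-1}\otimes V,F')\to(T_j\otimes V,F)$ is given by finitely many such coefficients. For each $b$, the coefficients $\alpha$ with $b'=b$ form an $r(j,b)\times\ell(j,b)$ matrix $X_{j,b}=S_b(g_j)$.

The morphism $g_j$ is an isomorphism if and only if all $X_{j,b}$ are invertible. Necessity follows from functoriality of $S_b$. For sufficiency, compose with the inverses of the $X_{j,b}$ to get a map $1+\nu$. Each $\alpha$-term of $\nu$ lowers $p+q$, and any product containing two $\beta$-terms vanishes. So $\nu$ is nilpotent, and a finite geometric series inverts $1+\nu$.

Let $\mathcal L$ be the free product of the rings $L(r(j,b),\ell(j,b))$ and the free ring on the remaining coefficients and the $c_i$. An $\mathcal L$-module structure on $V$ is then exactly a choice of data for Construction 6 with $U_j=T_j\otimes V$.

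**The map $\varphi$.** Choose an integer matrix $e_j$ on $T_j$ which is the identity on $F_k$ and maps $F'_k$ into $F_{k-1}$, where $k=k_j$. With $h_j=g_j\psi_{j-1}$, Construction 6 reads
$$a_j=-(h_j^{-1}e_jh_j)_{k,k+1},\qquad \psi_j=h_jP_j,\qquad t_i=-W_m(2i-1,2i).$$
Let $\eta$ be the contraction $Dx\mapsto x\mapsto0$ on each bar of $(T_m,F')$. Then $t_i^{-1}=\epsilon_{2i-1}(\psi_m^{-1}\eta\psi_m)_{2i,2i-1}$, as one sees from $D\eta+\eta D=1$ on $F_{2i}/F_{2i-2}$.

By induction, these formulas give computable elements of $\mathcal L$ that do not depend on $V$. Taking $V=\mathcal L$ shows that they define a homomorphism $\varphi:A\to\mathcal L$ with $\varphi\partial=0$. On any $\mathcal L$-module, Construction 6 gives the action through $\varphi$.

**The map $\bar A\to\mathcal L$ splits.** The proof of Theorem A gave a nonzero representation, so $\bar A\ne0$. Apply Theorem 8 to $M=\bar A$. We obtain an $\mathcal L$-module $V$ and an $A$-linear surjection $\pi:V\to\bar A$. Choose $v$ with $\pi v=1$. Then $l\mapsto\pi(lv)$ is a left inverse of $\bar A\to\mathcal L$.

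The next lemma is an integral form of the theorem of [DR]. Its proof uses Theorem B.

**Lemma 9.** *The map $H(A)\to\bar A$ is split injective.*

*Proof.* Put $H=H(A)$. Since $H$ is free, there is an additive map $\iota:H\to A$ choosing representative cycles. Write $\lambda(x)$ for left multiplication by $x$. We make $A\oplus H$ an $A$-module, with $\delta(u,h)=(\partial u+\iota h,0)$ and with $x$ acting by
$$\begin{pmatrix}\lambda(x)&K(x)\\0&\rho(x)\end{pmatrix}.$$
The module identity for $x$ says
$$\rho(\partial x)=0,\qquad \partial K(x)+\iota\rho(x)=K(\partial x)+(-1)^{|x|}\lambda(x)\iota.\tag{6}$$

It suffices to arrange (6) on generators. We take the $t_i$ first, then the $a_j$ in order, then the $c_i$. Let $x$ be the next generator. The right side $u$ of the second equation is already defined.

Equation (6) for $\partial x$ gives $\partial u=-\iota\rho(\partial x)$. No nonzero element of $\iota H$ is a boundary. So $\rho(\partial x)=0$, and $u$ takes values in the cycles $\iota H\oplus\partial A$. As $H$ is free, we can write $u=\iota\rho(x)+\partial K(x)$. This defines the action of $x$.

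For $x=t_i$, the map $\rho(t_i)$ is multiplication by $[t_i]$. So the matrix of $t_i$ is invertible, and $t_i^{-1}$ acts by its inverse.

For a homogeneous cycle $z$, equation (6) gives $\rho(z)[1]=(-1)^{|z|}[z]$. Hence $x\mapsto(-1)^{|x|}\rho(x)[1]$ induces a left inverse $\bar A\to H$. ∎

**The algorithm.** If there is no branched ruling, every cycle is a boundary and $\bar A=0$. Otherwise, split injections remain injective after tensoring with $R$. By Theorem B, a cycle $z\in A\otimes R$ is therefore a boundary if and only if $\varphi(z)=0$ in $\mathcal L\otimes R$. The same test decides equality in $\bar A\otimes R$.

It remains to recall the standard normal form in $\mathcal L$. In each factor $L(r,\ell)$, use the rewriting rules
$$x_{i\ell}y_{\ell i'}\to\delta_{ii'}-\sum_{h<\ell}x_{ih}y_{hi'},\qquad y_{hr}x_{rh'}\to\delta_{hh'}-\sum_{i<r}y_{hi}x_{ih'},$$
where $\delta_{ii'}$ is the Kronecker symbol. The rules lower the sum of the subscripts, so rewriting terminates. The only overlaps are $x_{i\ell}y_{\ell r}x_{rh}$ and $y_{hr}x_{r\ell}y_{\ell i}$, and direct expansion shows that both resolve. By the diamond lemma [Be], the irreducible words form a $\mathbb Z$-basis of $\mathcal L$. So equality in $\mathcal L\otimes R$ is decidable for the stated rings $R$. This proves Theorem C. ∎

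## 8. Proof of Theorem D

### Parts 1 and 2

Given a ruling of weight $d$, take $V=\Bbbk^d$. Let $U_j$ be the sum of the models at the $j$th crossing, tensored with $\Bbbk$ and repeated according to their weights. The matching conditions provide the $g_j$, and Construction 6 gives a representation.

For the converse we prove the following claim. For any finite-dimensional acyclic crossing complex $C$ over $\Bbbk$, there is a multiset of tiles in which each bar $b$ occurs $\dim S_b$ times as a left bar and $\dim S'_b$ times as a right bar.

The $S_b$ are the joint graded pieces of two filtrations of $C/\ker D$. Hence $\sum_b\dim S_b=\frac12\dim C$. If $C\ne0$, Lemma 4 gives a morphism $f:T\otimes\Bbbk\to C$ from a model, which is injective on all $S_b$ and all $S'_b$.

Extend the image classes to bases of the $S_b$. This extends $f$ to a morphism from a sum of bars to $(C,F)$ which is bijective on every $S_b$. By Lemma 2 and the dimension count, the extension is a filtered isomorphism. So $f$ is a split injection for $F$, and likewise for $F'$.

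Give the cokernel of $f$ the induced filtrations. It is acyclic and satisfies $F_k+F'_k=F_{k+1}$. Counting dimensions gives $F_k\cap F'_k=F_{k-1}$. So it is a crossing complex, and its bars are those of $C$ with the bars of $T$ removed. The claim follows by induction on $\dim C$.

For a $d$-dimensional representation $V$, apply the claim to each $C_{j-1}(V)$. By Lemma 3 there are no degenerate bars, and the weights at the two ends are as required. This proves part 1.

The conditions on the weights are linear and homogeneous in the weights and $d$. So a ruling of some positive weight exists exactly when they have a nonnegative rational solution with $d=1$. This is a linear program of polynomial size, which proves part 2.

### Part 3

**An auxiliary plat.** Take $2n+2$ strands, named $y,z,p_1,q_1,\dots,p_n,q_n$ from the top at the left end. Let $u$ be the following word. First rearrange the strands into the order $y,z,p_1,\dots,p_n,q_1,\dots,q_n$, with no two crossing twice. Then apply $\sigma_2\cdots\sigma_{n+1}\,\sigma_{n+1}\cdots\sigma_2$, which moves $z$ down across the $p_i$ and back.

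Let $\Delta$ be a half twist of the last $2n$ strands. Let $\gamma=\sigma_3\cdots\sigma_{n+1}$, and let $\bar u$ be $u$ read backwards. Put
$$\beta=u\,\sigma_1\Delta\,\gamma\,\bar u .$$
In the plat of $\beta$, the strands $y,z$ form one component. The other $2n$ strands form a second component, since $\gamma$ is an $n$-cycle.

The tiles of $\beta$ have a matching system of weights, with weight $n$ on the top cusp bar at each end and weight $1$ on the other cusp bars. To construct it, let all bars pass along $u$, with one exception. When $z$ moves down across $p_i$, give weight $1$ to the switch of $\{y,z\}$ and $\{p_i,q_i\}$.

After $u$, the bars are $\{y,p_i\}$ and $\{z,q_i\}$, each of weight $1$. They pass through $\sigma_1\Delta\gamma$ and return to the same set of positions. On $\bar u$, use the mirror image of the weights on $u$.

**The knot.** Replace each strand of $\beta$ by a *cable* of two parallel strands. Thus $\sigma_k$ becomes $\sigma_{2k}\sigma_{2k-1}\sigma_{2k+1}\sigma_{2k}$. Call the resulting word $\beta^{(2)}$. Put $\kappa=\sigma_2\sigma_6\cdots\sigma_{4n+2}$. Let $K_n$ be the plat on $N=4n+4$ strands with word
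$$\sigma_4\,\kappa\,\sigma_1^2\ \beta^{(2)}\ \kappa\,\sigma_2\sigma_6 .$$

In the plat of $\beta^{(2)}$ alone, each cable closes up to one component. A squared crossing does not affect the components. Each remaining inserted crossing joins two cables. These joins occur at every cusp of $\beta$ except the first two right cusps, and between $z$ and $p_1$. They form a spanning tree on the set of cables. Hence $K_n$ is a knot.

**$K_n$ has a ruling of weight $n$.** Replace each bar $\{p,q\}$ of $\beta$ by the bars $\{2p-1,2q-1\}$ and $\{2p,2q\}$, with the same weight. In each cable of the second component, also join the two strands by a bar of weight $n-1$. These internal bars always pass along $\beta^{(2)}$.

A pass of $\beta$ becomes a sequence of passes. For a switch of $\beta$, the four bars pass at both copies of $\sigma_{2k}$, and they switch in pairs at $\sigma_{2k-1}$ and $\sigma_{2k+1}$.

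Each crossing of $\kappa$ corresponds to a cusp bar of $\beta$, of weight $w\in\{1,n\}$. There, let weight $w$ of each of the two adjacent cusp bars pass, and let weight $n-w$ switch. All bars pass at $\sigma_1^2$. This is allowed because the first cable has no internal bar. At the outer crossings $\sigma_4,\sigma_2,\sigma_6$, the adjacent cusp bars switch with their full weight.

This is a ruling of weight $n$. By part 1 and direct sums, there are representations of every dimension divisible by $n$.

**The dimension is always divisible by $n$.** Let $V$ be a $d$-dimensional representation. In a slice between doubled crossings, each cable has a subquotient complex $F_{2p}/F_{2p-2}$. This is the cone of an endomorphism of $V$, so its homology has even dimension.

Consider a word in which no two strands cross twice. The product of its matrices $P_j$ is a block upper unitriangular matrix times the permutation matrix of the word. Indeed, write each $P_j$ as an elementary matrix times a transposition, and move the transpositions to the right.

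It follows that when consecutive cables perform a half twist, the filtrations by cables before and after the twist are opposite. Their intersections split the corresponding subquotient as the direct sum of the complexes of the cables. In particular, the complex of each cable is carried isomorphically through each doubled crossing. So each cable has a well-defined homology dimension.

At the right end of $\beta^{(2)}$, every $F_{4i}$ is acyclic, since no later crossing changes it. At the left end, the same holds for $i\ge2$. Hence two cables have equal homology dimension if they meet at a right cusp of $\beta$, or at a left cusp other than the first two. All $2n$ cables of the second component therefore have the same even homology dimension $h$.

The cables $y$ and $z$ also have equal homology dimension. It is $2d$, because $W(1,2)=0$ just after $\sigma_1^2$.

Finally, consider the doubled word $\sigma_1\Delta$. The splitting above gives
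$$\dim H(F_4)=4d,\qquad \dim H(F_N/F_4)=2nh .$$
These dimensions are equal because $F_N$ is acyclic. So $d=n\cdot(h/2)$, and $n$ divides $d$. ∎
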